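\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\numberwithin{equation}{section}

\title{An exact bound for Thomass\'e's directed path problem\\
at every girth and large out-degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cheng and Folz conjectured that minimum out-degree $d$ and girth $g$ force a
directed path of length $\lceil g/2\rceil d$. The case $g=3$ is Thomass\'e's
path conjecture, which was proved recently. We prove their conjecture for all
$g\ge4$ and $d\ge g^C$, where $C$ is an absolute constant, and show that the
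optimal bound in this range is exactly $\lceil g/2\rceil d+g-2$.
\end{abstract}

\section{Introduction}

Minimum out-degree $d$ always forces a directed path of length $d$, and complete
digraphs show that no more is true when cycles of length two are allowed.
Thomass\'e~\cite{Thomasse} asked how much is gained by forbidding short cycles.
He conjectured that the bound becomes $2d$ for oriented graphs, and $(g-1)d$ for
digraphs of girth $g$.

The question for oriented graphs is now settled. Jackson~\cite{Jackson} had
obtained $2d$ under an additional in-degree condition. Without it, Cheng and
Keevash~\cite{CK} published the bound $3d/2$, and Ren, Xue and Yang~\cite{RXY}
reached $2d-O(d\log\log d/\log d)$. Cheng and Folz~\cite{CF} and
Brukhman~\cite{Brukhman} then proved the bound $2d$. In~\cite{CF} it is raised to
$2d+1$, except for disjoint unions of regular tournaments.

The bound $(g-1)d$, on the other hand, is false. Bai and Manoussakis~\cite{BM}
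showed this for even $g\ge4$, and Cheng and Keevash~\cite{CK} for all $g\ge4$.
The following corrected form is \cite[Conjecture~4.1]{CF}.

\begin{conjecture}[Cheng--Folz]\label{conj}
Every digraph of girth $g\ge3$ and minimum out-degree at least $d$ contains a
directed path of length $\lceil g/2\rceil d$.
\end{conjecture}

Cheng and Keevash found paths of length $\Omega(gd/\log d)$ in almost regular
digraphs. For general digraphs with $d$ large in terms of $g$, we know of no
published bound above $2d+1$. We determine the best possible bound whenever $d$
is at least a fixed power of $g$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all integers $g\ge4$ and
$d\ge g^C$, every digraph of girth at least $g$ and minimum out-degree at least
$d$ contains a directed path of length
\[
  \lceil g/2\rceil d+g-2 .
\]
For all such $g$ and $d$, this bound is best possible.
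\end{theorem}

Together with \cite{Brukhman,CF}, this proves Conjecture~\ref{conj} for all
$d\ge g^C$. Our argument does not cover $d<g^C$, where the conjecture remains
open for $g\ge5$.

Sharpness comes from the construction in~\cite{CK}. Let $a=\lfloor g/2\rfloor$
and $b=\lceil g/2\rceil$, and take $d+1$ vertices, called hubs. Give one hub a
private sequence of $a-1$ layers and every other hub a private sequence of $b-1$
layers, each layer having $d$ vertices. Add all arcs from a hub to its first
layer, from each layer to the next, and from its last layer to the other hubs.
All out-degrees equal $d$. Every cycle visits at least two hubs, so the girth is
$a+b=g$. A path has at most $b-1$ vertices before its first hub, and hence at
most $(b-1)+a+bd$ vertices in all. Its length is thus at most
$bd+g-2$.\footnote{The arXiv version of \cite{CK} states the smaller value
$bd+a-1$. For $d\ge2$, however, a path can start in a first layer, visit every
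hub and finish in a last layer, which gives $b-1$ further arcs.}

\paragraph{Proof idea.}
We first show that if all paths are short then, in some subdigraph of almost the
same out-degree, disjoint cycles cannot cover many more vertices than a longest
path has. By duality, the vertices of this subdigraph have integer prices, of
total at most about $bd$, such that every cycle costs at least its length. Prices
below $b$ turn out to be inefficient. Hence about $d$ vertices have price exactly
$b$, and these behave like the hubs above.

For the exact bound, we grow a short path from every vertex that can serve as a
hub and join these paths by a Hamilton cycle in an auxiliary digraph. When $g$ is
odd, the girth only guarantees $b-1$ vertices on some of the short paths. A
rotation argument recovers the missing vertices.

\subsection{Notation}

Digraphs are finite and have no loops or parallel arcs. Paths, cycles and walks
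are directed, and disjoint means vertex-disjoint. We write $\delta^+(D)$ for the
minimum out-degree and $\ell(D)$ for the largest number of arcs on a path. The
\emph{end} of a path is its last vertex. We say that $u$ \emph{misses} $v$ if
$u\to v$ is not an arc, so every vertex misses itself. In an oriented graph on
$s\ge1$ vertices, some vertex misses at least $(s+1)/2$ vertices.

Throughout, $d$ exceeds a sufficiently large absolute constant, and
\[
  a=\lfloor g/2\rfloor,\qquad b=\lceil g/2\rceil,\qquad
  r=\lfloor d^{1/120}\rfloor .
\]
The constants in $O(\cdot)$ are absolute.

\section{From prices to long paths}\label{sec:main}

A \emph{pricing} of a digraph on $V$ is a function $c:V\to\mathbb Z_{\ge0}$ for
which some $\varphi:V\to\mathbb Z$ satisfies
\begin{equation}\label{eq:pricing}
  \varphi(v)+c(v)\ge\varphi(u)+1\qquad\text{for every arc }u\to v .
\end{equation}
Write $c(U)=\sum_{v\in U}c(v)$, and call $v$ \emph{priced} if $c(v)>0$. By
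\eqref{eq:pricing}, the price of a closed walk, counted with multiplicity, is at
least its length. In particular, the unpriced vertices span no cycle. A
\emph{branch} of a priced vertex $x$ is a maximal path starting at $x$ whose other
vertices are unpriced. All out-neighbours of the end of a branch are priced.

We use three lemmas. The first does not involve the girth.

\begin{lemma}[Pricing]\label{lem:pricing}
Let $D$ be a digraph with $\delta^+(D)\ge d$ whose longest paths have $p\le rd$
vertices. Then $D$ has a nonempty subdigraph $D'$ with
$\delta^+(D')\ge(1-7/r)d$ that admits a pricing of total at most $(1+3/r)p$.
\end{lemma}

\begin{lemma}[Extremal case]\label{lem:extremal}
Let $4\le g\le r^{1/100}$ and $\varepsilon=r^{-1/2}$. Let $D$ have girth at least
$g$ and all out-degrees equal to $d$. Suppose that a nonempty subdigraph $D'$ with
$\delta^+(D')\ge(1-\varepsilon)d$ has a pricing with at most $(1+\varepsilon)d$
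priced vertices, of which at most $\varepsilon d$ have price other than $b$. Then
$\ell(D)\ge bd+g-2$.
\end{lemma}

These are proved in Sections~\ref{sec:pricing} and~\ref{sec:extremal}. The third
lemma refines the ball-growing argument of Bang-Jensen, Wang and
Wang~\cite[Section~5]{BWW}, which gives the coefficient $g/2$ for real prices.

\begin{lemma}[Low prices]\label{lem:low}
Let $g\ge4$ and $\eta=1/(200b^4)$. Let $H$ be a digraph on $V\ne\varnothing$, and
let $c:V\to\{1,\dots,b-1\}$ give every cycle price at least $g$. Then
$c(V)\ge(b+\eta)\delta^+(H)$.
\end{lemma}

\begin{proof}
Take a counterexample with $n=|V|$ minimum. For nonempty $U\subseteq V$, let
$\partial U$ be the set of out-neighbours of $U$ outside $U$. Since
$\delta^+(H[U])\ge\delta^+(H)-|\partial U|$, minimality gives
\begin{equation}\label{eq:boundary}
  (b+\eta)|\partial U|-c(V\setminus U)\ge0 .
\end{equation}
Put $s(u)=b-c(u)\ge1$. For $u\ne v$, let $\rho=\rho(u,v)$ be the least price of
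the interior of a path from $u$ to $v$, or $\infty$ if there is no such path. Let
$U_j$ consist of $u$ and all $v$ with $\rho+c(v)\le j$. Every $v\in\partial U_j$
satisfies $\rho\le j<\rho+c(v)$. Summing \eqref{eq:boundary} for $U_j$ over
$0\le j<s(u)$ gives $\sum_{v\ne u}f(u,v)\ge0$, where
\[
  f(u,v)=\begin{cases}
    -s(u)c(v)&\text{if }\rho\ge s(u),\\
    \min\{c(v),s(u)-\rho\}\,(s(v)+\eta)-\rho\,c(v)&\text{if }\rho<s(u).
  \end{cases}
\]
Hence the sum of $c(u)f(u,v)+c(v)f(v,u)$ over all unordered pairs is nonnegative.

Closed walks have price at least $2b-1$, so
$\rho(u,v)+\rho(v,u)\ge s(u)+s(v)-1$. We may therefore label each pair so that
$\rho(v,u)\ge s(v)$. It then contributes $c(u)\bigl(f(u,v)-s(v)c(v)\bigr)$. Call
the pair, and its arc, \emph{tight} if $u\to v$ and $c(u)+c(v)\le b$. A tight pair
contributes $\eta c(u)c(v)\le\eta b^2$. Any other pair has $\rho(u,v)\ge1$ or
$s(u)\le c(v)-1$, and contributes at most $-1/2$. Thus at most $\eta b^2n^2$ pairs
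are not tight.

Delete the vertices lying in more than $n/(10b)$ pairs that are not tight. There
are at most $n/(10b)$ of them. As $\delta^+(H)>n/(2b)$, the tight arcs on the
remaining vertices form a digraph $H'$ with $\delta^+(H')>3n/(10b)$. A cycle of
$H'$ of length at most three would have price at most $3b/2<g$, so there is none.
Let $u$ have minimum out-degree in $H'$, with out-neighbourhood $A$. Some $v\in A$
has fewer than $|A|/2$ out-neighbours in $A$, and hence more than
$|A|/2>n/(10b)$ outside $A$. None of these is equal or adjacent to $u$ in $H'$.
Thus $u$ should have been deleted, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
Sharpness was shown in the introduction. Choose $C$ so that $d\ge g^C$ makes $d$
sufficiently large and gives $g\le r^{1/100}$. Suppose that $D$ is a
counterexample. After deleting arcs, we may assume that all its out-degrees equal
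$d$. Put $\delta=(1-7/r)d$. Lemma~\ref{lem:pricing} gives $D'$ with
$\delta^+(D')\ge\delta$ and a pricing $c$ with
\begin{equation}\label{eq:total}
  c(V(D'))\le bd+O(gd/r).
\end{equation}

Let $h$ be the number of vertices of price at least $b$, and suppose that
$h<\delta$. Define $H$ on the vertices with price in $\{1,\dots,b-1\}$ by fixing
a branch of each such $x$, and putting $x\to x'$ when its end sends an arc of $D'$
to $x'$. The end of any branch has at least $\delta$ priced out-neighbours, so $H$
is nonempty and $\delta^+(H)\ge\delta-h$. A loop or cycle of $H$ gives a closed
walk of $D'$ of the same price, and this price is at least $g$. So $H$ has no
loops, and Lemma~\ref{lem:low} gives
\[
  c(V(D'))\ge bh+(b+\eta)(\delta-h)=b\delta+\eta(\delta-h).
\]
By \eqref{eq:total} we obtain $h\ge d-O(g^5d/r)$, which also holds if
$h\ge\delta$.

The number of priced vertices with price other than $b$ is at most
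$c(V(D'))-bh=O(g^6d/r)$. Also $h\le d+O(d/r)$ by \eqref{eq:total}. Since
$g^6/r\le r^{-0.94}$, Lemma~\ref{lem:extremal} applies and gives
$\ell(D)\ge bd+g-2$, a contradiction.
\end{proof}

\section{Proof of the pricing lemma (Lemma \ref{lem:pricing})}\label{sec:pricing}

Note that $p>d$. By deleting arcs and passing to a sink strong component, we may
assume that $D$ is strongly connected, all out-degrees equal $d$, and every path
has at most $p$ vertices.

In any digraph, call a nonempty vertex set \emph{$m$-closed} if each of its
vertices has fewer than $m$ out-neighbours outside it. Call $T$
\emph{$m$-attracting} if it meets every $m$-closed set. In that case the vertices
outside $T$ can be listed greedily so that each $v\notin T$ has a set $A_{T,v}$ of
at least $m$ out-neighbours lying in $T$ or earlier in the list. Moving repeatedly
from $v$ to any vertex of $A_{T,v}$ traces a path that ends in $T$.

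\subsection{Passing to a small subdigraph}

The order of $D$ may be arbitrarily large, so we reduce it before using union
bounds. Our first claim is inspired by the heaviest-arc argument of Bollob\'as and
Scott~\cite{BS}.

\begin{claim}\label{cl:winding}
Let $H$ be a nonempty digraph with $\delta^+(H)\ge k$, and let $A$ be a set of arcs
meeting every cycle. Then some path of $H$ contains at least $k-1$ arcs of $A$.
\end{claim}

\begin{poc}
Order the vertices so that all arcs outside $A$ go forwards. Place them clockwise
on a circle in this order, and draw each arc clockwise along the circle. Let $S_0$
be a sink strong component and choose $v_0\in S_0$. While $|S_i|>1$, let $S_{i+1}$
be a sink strong component of $H[S_i]-v_i$. It contains an in-neighbour of $v_i$.
Let $v_{i+1}$ be the one whose arc to $v_i$ is longest.

The process stops with $S_t=\{v_t\}$, and all out-neighbours of $v_t$ lie on the
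path $v_tv_{t-1}\cdots v_0$. If $v_t\to v_i$, then $v_t$ was a candidate for
$v_{i+1}$, so the arc $v_{i+1}\to v_i$ covers the gap just after $v_t$. The path
therefore crosses this gap at least $k$ times. Hence it crosses the gap between the
last and first vertices of the order at least $k-1$ times, each time by an arc of
$A$.
\end{poc}

\begin{claim}\label{cl:indegree}
There is a nonempty subdigraph $D_1$ with $\delta^+(D_1)\ge(1-1/r)d$ and all
in-degrees at most $d^{r^3+1}$.
\end{claim}

\begin{poc}
Let $\pi>0$ be the stationary distribution of the random walk on $D$, so that
$d\pi(v)=\sum_{u\to v}\pi(u)$. The function $\log_d\pi$ falls by at most $1$ along
an arc, so any two of its values differ by at most $p$. Call an arc \emph{steep}
if $\log_d\pi$ rises by more than $r^3$ along it. A path has at most
$2p/r^3\le2d/r^2$ steep arcs, and each vertex receives at most $d^{r^3+1}$ arcs
that are not steep.

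Delete the steep arcs, and then repeatedly delete a vertex of out-degree less than
$(1-1/r)d$. We must show that something remains. If not, each vertex has more than
$d/r$ outgoing arcs in $D$ that are steep or lead to a vertex deleted earlier.
Every cycle formed by these arcs contains a steep arc. Claim~\ref{cl:winding} then
gives a path with at least $d/r-1>2d/r^2$ steep arcs, a contradiction.
\end{poc}

As in \cite{CK}, a bound on the in-degrees makes the local lemma available.

\begin{theorem}[Local lemma \cite{EL}]\label{thm:lll}
Let $N\ge1$. Suppose that each of finitely many events has probability at most $q$
and is mutually independent of all but at most $N$ of the others. If $4qN\le1$,
then with positive probability none of them occurs.
\end{theorem}

\begin{claim}\label{cl:small}
There is a nonempty subdigraph $D_2$ of order $n\le e^{r^{10}}$ with
$\delta^+(D_2)\ge(1-3/r)d$ in which any two $(d/r^{12})$-closed sets intersect.
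\end{claim}

\begin{poc}
Work in $D_1$, and suppose that every $(d/r)$-closed set has more than
$e^{r^{10}}$ vertices. Starting from one vertex, we build a path in
$\lfloor d/(3r^7)\rfloor$ stages. Each stage adds at least $r^9$ vertices, at most
$r^6$ of which lie in any one out-neighbourhood.

Let $T$ consist of the vertices not within distance $r^9$ from the current end.
Its complement has at most $2d^{r^9}\le e^{r^{10}}$ vertices, so $T$ is
$(d/r)$-attracting. Each $A_{T,v}$ contains at least $d/(2r)$ vertices off the
current path. Select vertices independently with probability $4r^5/d$. Call $v$
bad if it has more than $r^6$ selected out-neighbours, or if $v\notin T$ and no
vertex of $A_{T,v}$ off the path is selected. This has probability at most
$(4e/r)^{r^6}+e^{-2r^4}\le2e^{-2r^4}$. It depends only on the out-neighbourhood of
$v$, which meets at most $d^{r^3+2}\le e^{r^4}$ others. By Theorem~\ref{thm:lll},
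some selection has no bad vertex. Extending the path to $T$ through selected
vertices completes the stage.

The final path has more than $rd$ vertices, which is impossible. So we may pass to
the subdigraph induced by a $(d/r)$-closed set of size at most $e^{r^{10}}$. While
there are two disjoint $(d/r^{12})$-closed sets, pass to the smaller one. This
happens at most $2r^{10}$ times and lowers the minimum out-degree by at most $d/r$
in total.
\end{poc}

\subsection{Reserving connections}

From now on we work in $D_2$. Call $u$ a \emph{gate} if its in-neighbourhood is
$(d/r^{25})$-attracting. For every other vertex $u$, fix a $(d/r^{25})$-closed set
$S_u$ containing no in-neighbour of $u$. By Claim~\ref{cl:small} and induction, an
intersection of at most $r^{13}$ sets $S_u$ is nonempty and $(d/r^{12})$-closed.
It is therefore also $(d/r^{25})$-attracting. The \emph{targets} are these
intersections, including $V(D_2)$, and the in-neighbourhoods of gates. There are
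at most $e^{r^{24}}$ targets $T$. For each of them fix sets $A_{T,v}$ of size at
least $d/r^{25}$.

Let $J=\lfloor d/(2r^{51})\rfloor$. Form disjoint sets $R_1,\dots,R_{2J}$, with
union $R$, by placing the vertices independently, each going to any given $R_i$
with probability $r^{50}/d$. A given $R_i$ avoids a given $A_{T,v}$ with
probability at most $e^{-r^{25}}$. By Chernoff's bound, a given vertex has more
than $2d/r$ out-neighbours in $R$ with probability at most $e^{-d/(3r)}$. Fix a
choice for which none of these events occurs. Then, for each $i$, every vertex has
a path to every target that lies in $R_i$ after its first vertex.

A \emph{packing} consists of one nonempty path and any number of cycles, all
disjoint, where each cycle contains a gate and has at least $r^{56}$ vertices.
Systems of one path and long cycles, and rotations of them, are also central to
\cite{Brukhman,CF}.

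\begin{claim}\label{cl:packing}
There are a packing $\mathcal P$ on a set $Z$ with $|Z|\le p$ and a
$(d/r^{12})$-closed set $S$ such that:
\begin{enumerate}
\item[(i)] the end $v_0$ of the path of $\mathcal P$ lies in $S$;
\item[(ii)] each vertex of $S$ has fewer than $d/r$ out-neighbours in
$Z\setminus R$ that are not gates;
\item[(iii)] every packing avoiding $R\setminus Z$ has at most $|Z|+r^{53}$
vertices.
\end{enumerate}
\end{claim}

\begin{poc}
Let $N_i$ be the largest order of a packing avoiding $R_1,\dots,R_i$. If $i\ge J$,
the path of such a packing can be extended through any $J$ or fewer of its cycles:
we reach a gate of each cycle through its own set among $R_1,\dots,R_J$, and then
go round the cycle. Since $Jr^{56}>p$, the packing has fewer than $J$ cycles, and
so $N_i\le p$. Hence $N_{i-1}-N_i\le p/J\le r^{53}$ for some $J<i\le2J$.

Take a packing attaining $N_i$, and let $X$ be the set of its vertices that are not
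gates. If $X=\varnothing$, let $S=V(D_2)$. Otherwise sample $r^{13}$ elements of
$X$ independently and uniformly. A vertex with at least $d/r$ out-neighbours in $X$
misses the whole sample with probability at most
$(1-r^{-2})^{r^{13}}<1/n$. Fix a sample for which this never happens, and let $S$
be the intersection of the sets $S_u$ over the sample. Finally extend the path of
the packing through $R_i$ to the target $S$. The new packing avoids
$R_1,\dots,R_{i-1}$ and has the required properties.
\end{poc}

\subsection{Reading prices from rotations}

For $v\in Z$, write $v^+$ and $v^-$ for its successor and predecessor in
$\mathcal P$, when they exist. Two vertices are \emph{near} if one is at most
$r^{56}$ arcs after the other on a component of $\mathcal P$. A \emph{run} is a
sequence $v_0,v_1,\dots,v_k$ of distinct vertices, with $k\le r^{55}$, in which
each $v_j$ arises by one of three moves.
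\begin{itemize}
\item A \emph{step}: $v_{j-1}\to v_j$ and $v_j\notin Z\cup R$.
\item A \emph{jump}: $v_j\in Z$, the vertex $v_j^+$ is a gate,
$v_{j-1}\to v_j^+$, and $v_j$ is near none of $v_0,\dots,v_{j-1}$.
\item A \emph{retreat}: $v_{j-1}\in Z$ and $v_j=v_{j-1}^-$.
\end{itemize}
The \emph{gain} of a run is the number of steps minus the number of retreats.

\begin{claim}\label{cl:gain}
Every run has gain at most $r^{53}$.
\end{claim}

\begin{poc}
We modify $\mathcal P$ move by move. After move $j$ the path will end at $v_j$, and
every vertex of $Z\setminus\{v_0,\dots,v_j\}$ will still have its original outgoing
arc. A step appends $v_j$, and a retreat deletes $v_{j-1}$. A jump replaces
$v_j\to v_j^+$ by $v_{j-1}\to v_j^+$. This either absorbs a cycle into the path or
splits a cycle off it. A new cycle contains the gate $v_j^+$, and follows
$\mathcal P$ from there until it meets one of $v_0,\dots,v_{j-1}$. It therefore has
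at least $r^{56}$ vertices. We thus always have a packing avoiding $R\setminus Z$,
and Claim~\ref{cl:packing}(iii) applies.
\end{poc}

The \emph{score} of a run with $k$ moves is its gain minus $k/r$. Let $\alpha(v)$
be the maximum of $-r^3$ and the scores of all runs ending at $v$. Then
$\alpha\le r^{53}$ and $\alpha(v_0)\ge0$. Whenever $\alpha(v)>-r^3$, fix a run
attaining $\alpha(v)$. By Claim~\ref{cl:gain} it has at most $r^{54}+r^4$ moves, so
there is room for another. Define
\[
  \omega(v)=\alpha(v^-)-\alpha(v)+1+1/r
\]
if $v^-$ exists, and $\omega(v)=0$ otherwise.

\begin{claim}\label{cl:omega}
We have $\omega\ge0$ and $\sum_v\omega(v)\le(1+1/r)p+r^{53}$.
\end{claim}

\begin{poc}
The bound on the sum follows by telescoping along $\mathcal P$. For the first
assertion, we may assume that $v^-$ exists and $\alpha(v)>-r^3$. The run fixed for
$v$ ends in a possibly empty string of retreats from some $v_j$, where $j=0$ or
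$v_j$ arises by a jump. The vertex $v^-$ is near $v_j$, so it is not among
$v_0,\dots,v_{j-1}$. It is not among $v_j,\dots,v_k$ either, because the cycles of
$\mathcal P$ have more than $k+1$ vertices. We may therefore add a retreat, which
gives $\alpha(v^-)\ge\alpha(v)-1-1/r$.
\end{poc}

By averaging, there is $t\in(-r^3,0)$ for which the set
$M=\{v:\alpha(v)\le t<\alpha(v)+\omega(v)\}$ has size at most $2p/r^3\le2d/r^2$.
Let $V'=\{u\in S:\alpha(u)>t\}$, which contains $v_0$. For $u\in V'$, keep an arc
$u\to v$ if $v\in S\setminus(R\cup M)$ and the run fixed for $u$ can be continued
by a step to $v$ or by a jump to $v^-$. The conditions on distinctness and
nearness, and the start of the path, exclude at most $3r^{111}$ vertices $v$. By
Claim~\ref{cl:packing}(ii), the number of arcs lost at $u$ is at most
\[
  d/r^{12}+2d/r+2d/r^2+d/r+3r^{111}\le4d/r .
\]
A step gives $\alpha(v)\ge\alpha(u)+1-1/r$, and a jump gives
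$\alpha(v^-)\ge\alpha(u)-1/r$. Thus every kept arc satisfies
\begin{equation}\label{eq:real}
  \alpha(v)+\omega(v)\ge\alpha(u)+1-1/r .
\end{equation}
As $v\notin M$, it follows that $v\in V'$. The kept arcs therefore form a digraph
$D'$ on $V'$ with $\delta^+(D')\ge(1-7/r)d$. Summing \eqref{eq:real} round cycles
shows that disjoint cycles of $D'$ cover at most
$(1-1/r)^{-1}\sum_v\omega(v)\le(1+3/r)p$ vertices. It remains to obtain integer
prices.

\begin{theorem}[Egerv\'ary; see {\cite[Chapter~17]{Schrijver}}]\label{thm:eg}
Let a bipartite graph with integer edge weights have a perfect matching. Then its
vertices have integer labels whose total is the maximum weight of a perfect
matching, such that the two labels on each edge sum to at least its weight.
\end{theorem}

Take two copies $v_1,v_2$ of each $v\in V'$. Add an edge $u_1v_2$ of weight $1$ for
each arc $u\to v$ of $D'$, and an edge $v_1v_2$ of weight $0$ for each vertex.
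Perfect matchings correspond to families of disjoint cycles, and the weight counts
the covered vertices. If $f$ is the labelling from Theorem~\ref{thm:eg}, then
$c(v)=f(v_1)+f(v_2)$ is the required pricing, with $\varphi(v)=-f(v_1)$.\qed

\section{Proof of the extremal case (Lemma \ref{lem:extremal})}\label{sec:extremal}

We find a path with $bd+a+b-1$ vertices. Put
\[
  \beta=r^{-1/5},\qquad\sigma=r^{-1/10},\qquad\gamma=r^{-1/20}.
\]
Since $g\le r^{1/100}$, each of $g\varepsilon/\beta^2$, $g\beta/\sigma$,
$g\sigma/\gamma$ and $g^2\gamma$ tends to zero as $d\to\infty$.

\subsection{Choosing branches and stems}

Let $P$ be the set of priced vertices. Branches are always taken in $D'$. The end
of a branch has at least $(1-\varepsilon)d$ out-neighbours in $P$, so it misses at
most $2\varepsilon d$ vertices of $P$. Both statements hold already in $D'$. A set
\emph{blocks} $x\in P$ if it contains an unpriced vertex of every branch of $x$.

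\begin{claim}\label{cl:branches}
There is $X_0\subseteq P$ with $|X_0|\ge(1-3\beta)d$ such that all branches of
vertices of $X_0$ have exactly $b$ vertices, and any set of at most $2bd$ vertices
blocks at most $\beta d$ vertices of $X_0$.
\end{claim}

\begin{poc}
Call a vertex of price $b$ \emph{long} if it has a branch with more than $b$
vertices. If there is one, choose a long $x$ with $\varphi(x)$ maximum, and let $e$
be the end of such a branch. By \eqref{eq:pricing}, $\varphi(e)\ge\varphi(x)+b$, and
each out-neighbour $x'$ of $e$ in $D'$ of price $b$ has $\varphi(x')>\varphi(x)$.
No such $x'$ is long, so at most $2\varepsilon d$ vertices are long.

Call $x\in P$ \emph{thin} if, in $D'$, some vertex $u_x$ within distance $b-2$ from
$x$ has fewer than $\beta d$ unpriced out-neighbours. Then $u_x$ misses at most
$(\beta+2\varepsilon)d$ vertices of $P$. As $2b-2<g$, the relation $u_x\to x'$
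defines an oriented graph on the thin vertices. Hence at most
$2(\beta+2\varepsilon)d$ vertices are thin.

Let $X_0$ consist of the vertices of price $b$ that are neither long nor thin. It
has the stated size, and its branches have $b$ vertices. For $x\in X_0$, let $L_x$
be the set of unpriced vertices on branches of $x$. A vertex $v\in L_x$ reaches the
end $e$ of a branch within $b-2$ arcs. Since $2b-2<g$, this $e$ misses every
$x'\in X_0$ with $v\in L_{x'}$. Thus $v$ lies in at most $2\varepsilon d$ of the
sets $L_{x'}$. A set that blocks $x$ contains at least $\beta d$ vertices of $L_x$,
as otherwise we could avoid it greedily. A set of size at most $2bd$ therefore
blocks at most $4b\varepsilon d/\beta\le\beta d$ vertices of $X_0$.
\end{poc}

Take a maximal family of disjoint branches $B_x$ of vertices of $X_0$. Let $X$ be
the set of their starts and $e_x$ the end of $B_x$. The family blocks
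$X_0\setminus X$, so $|X|\ge(1-4\beta)d$. Let $Y$ be the set of vertices of $D$ with
at least $\gamma d$ in-neighbours among the $e_x$. Counting arcs from the $e_x$ to
vertices outside $P$, and missing arcs from the $e_x$ to $P$, gives
\begin{equation}\label{eq:Y}
  |Y\setminus P|\le2\varepsilon d/\gamma\le\beta d,\qquad
  |P\setminus Y|\le4\varepsilon d .
\end{equation}
In particular $|Y\setminus X|\le6\beta d$ and $|P\cup Y|\le(1+2\beta)d$. Write
$|Y|=d+1-\tau$. The integer $\tau$ may be negative, and $\tau\le6\varepsilon d$.

\begin{claim}\label{cl:stem}
If $y\in Y$ and $|U|\le\gamma d/4$, then some path with $a$ vertices starts at $y$
and has no other vertex in $Y\cup U$.
\end{claim}

\begin{poc}
At least $\gamma d$ vertices of $X$ reach $y$ within $b$ arcs. A vertex within
distance $a-2$ from $y$ misses all of them, since $a+b-1<g$. It therefore has at
least $\gamma d/2$ out-neighbours outside $Y$, and we can choose the path greedily.
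\end{poc}

\subsection{Growing the exceptional paths}\label{sec:grow}

For $W\subseteq Y$, a \emph{$W$-system} is a family of disjoint paths, one starting
at each vertex of $W$, each with at least $a$ vertices and no further vertex in
$Y$. The first $a$ vertices of a path form its \emph{stem}, and the rest are
\emph{tail vertices}. Write $U$ for the vertex set of the system and $E$ for its
set of tail vertices, so $|U|=a|W|+|E|$. An \emph{improvement} is a $W$-system
that has at most $b$ vertices outside $U$ and whose set of tail vertices properly
contains $E$.

We maintain a set $W$ with $Y\setminus X\subseteq W\subseteq Y$, a $W$-system, and
pairwise disjoint branches $B_x$ for $x\in Y\setminus W$. The set $Y$ and the
vertices $e_x$ stay fixed. A vertex is \emph{used} if it has ever belonged to $U$
or to some $B_x$.

\paragraph{The initial system.}
If $\tau\ge1$, we first choose $50b\tau$ disjoint paths, each consisting of some
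$B_x$ followed by one more vertex, and meeting $Y$ exactly in $x$. This can be done
greedily. By \eqref{eq:Y}, at least $3d/4$ of the $B_x$ meet $Y$ exactly in $x$, and
at least $d/2$ of these avoid the paths already chosen. The end of each misses all
of $B_x$, including $x$, so it has at least $\tau$ out-neighbours outside
$Y\cup B_x$. By the definition of $Y$, at most $50b(b+1)\tau\gamma d<\tau d/2$ of
these arcs enter the paths already chosen.

Next, whatever the value of $\tau$, add a stem for each vertex of $Y\setminus X$ by
Claim~\ref{cl:stem}. This gives a $W$-system with $|W|\le7\beta d$ and
$|U|\le7(b+1)\beta d$.

\paragraph{Repairs.}
Whenever a branch $B_x$ with $x\in Y\setminus W$ meets $U$, we \emph{repair} it
before doing anything else. If the used vertices do not block $x$, replace $B_x$ by
a branch of $x$ whose unpriced vertices are unused. Otherwise drop $B_x$, move $x$
to $W$, and give it a stem by Claim~\ref{cl:stem}.

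\paragraph{The process.}
Replace the system by an improvement as long as one exists and $|U|<\sigma d$. If
we stop with $|U|<\sigma d$, we say that the process \emph{stalls}.

Otherwise we run a second phase. Take the paths of the current system in turn, and
extend each by out-neighbours outside $Y\cup U$ for as long as possible. Stop when
all of them have been treated or $\lceil\sigma d\rceil$ vertices have been
appended. In either case the treated paths, including the one in progress, have at
least $\sigma d$ vertices in total.

\begin{claim}\label{cl:process}
Throughout the process, $|U|\le3\sigma d$ and $|W|\le8\beta d$. There are at most
$3b\sigma d$ repairs, and at most $2bd$ vertices are used.
\end{claim}

\begin{poc}
Suppose that $|U|\le4\sigma d$ so far, so that Claim~\ref{cl:stem} applies. After
the initial choice, each change of the system brings at most $b$ new vertices into
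$U$ and increases $|U|$. Hence at most $b|U|$ vertices have ever belonged to $U$.
Each causes at most one repair, because new branches avoid it. Thus at most
$b|X|+(b+b^2)|U|\le2bd$ vertices are used. They block every vertex moved to $W$ by a
repair, so there are at most $\beta d$ such vertices by Claim~\ref{cl:branches}. It
follows that $|W|\le8\beta d$ and $|U|\le2\sigma d+O(b\beta d)\le3\sigma d$. As
$|U|$ grows by at most $b$ at a time, the supposition never fails.
\end{poc}

\subsection{Counting the tail vertices}

In this subsection we assume that the process stalls, and prove that
\begin{equation}\label{eq:count}
  |U|+b|Y\setminus W|\ge bd+a .
\end{equation}
The set $E$ never loses a vertex. If $g$ is even, the left-hand side of
\eqref{eq:count} is $bd+a-b\tau+|E|$, and $|E|\ge b\tau$ by the choice of the
initial system.

Now let $g=2a+1$, so $a\ge2$, and put $w=|W|$. Suppose that \eqref{eq:count} fails,
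that is,
\begin{equation}\label{eq:fail}
  |E|-w+1<b\tau .
\end{equation}
If $\tau\ge1$, the initial system shows that $w\ge50b\tau$ and that $E$ spans
$50b\tau$ disjoint arcs. In particular $|E|<2w$ for every value of $\tau$.

Define a digraph $G$ on $Y\cup E$. Each vertex of $E$ keeps its out-neighbours in
$Y\cup E$, each $y\in W$ takes those of the last vertex of its stem, and vertices
of $Y\setminus W$ have none. Since $a+2\le2a<g$,
\begin{equation}\label{eq:G}
  \text{$G$ is oriented and has no directed triangle with two or more vertices in
  $E$.}
\end{equation}
An \emph{arrangement} is a partition of $W\cup E$ into $w$ paths of $G$ starting at
the vertices of $W$. We identify it with the corresponding $W$-system, which has
the same stems and the same set $E$.

\begin{claim}\label{cl:own}
Suppose that an end $v$ of an arrangement has an out-neighbour $z\notin Y\cup E$ in
$D$. Then $z$ lies in the stem of the path of $v$, and no other end has an
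out-neighbour on the cycle closed by $v\to z$.
\end{claim}

\begin{poc}
If $z\notin U$, append it. If $z$ lies in the stem of another path, move the part of
that path from $z$ onwards to follow $v$. If $z$ lies in the stem of the path of $v$
and another end sends an arc to the cycle, move the whole cycle, opened there, to
follow that end. In the last two cases, replace the broken stem using
Claim~\ref{cl:stem}. Each case gives an improvement, which is impossible.
\end{poc}

As in \cite{Brukhman,CF}, we compare a set of possible ends with the set of their
successors. Here no cycle may be left over, so we freeze the parts of paths that
would split off.

A \emph{frame} is a family of $m\ge0$ disjoint paths of $G[E]$, each with at least
three vertices. Let $K$ be their union. An arrangement \emph{respects} the frame if
each path of the frame is a final segment of one of its paths. Its $w-m$ ends
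outside $K$ are then \emph{free}. Two arrangements respecting the frame are
\emph{adjacent} if every vertex at which their outgoing arcs differ is a free end
of one of them. A connected component of this relation is a \emph{class}. A class
is \emph{isolated} if no free end of any member has an out-neighbour in $K$.

Every class of the empty frame is isolated. Choose a frame that has an isolated
class $\mathcal F$, with $m$ maximum. Since $3m\le|E|<2w$, we have $m<w$. Let $F$ be
the set of all free ends of members of $\mathcal F$, and let $Q$ be the set of
successors of vertices of $F$ in some member. Vertices outside $F$ have the same
successors in all members, and each vertex of $E$ is a successor exactly once.
Hence $Q$ does not depend on the member. Moreover $|Q|=|F|-(w-m)$, and $K$ is
disjoint from $F\cup Q$.

\begin{claim}\label{cl:closed}
Every $v\in F$ has exactly $d$ out-neighbours in $G$, and all lie in $Y\cup Q$.
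\end{claim}

\begin{poc}
Let $v$ be a free end of $\mathcal A\in\mathcal F$, and suppose that this end has an
out-neighbour $z\notin Y\cup Q$ in $D$. Then $z\notin K$. If $z\in E$ lies on another
path, move the part of that path from $z$ onwards to follow $v$. This gives an
adjacent arrangement in which the former predecessor of $z$ is a free end. Then
$z\in Q$, a contradiction.

By Claim~\ref{cl:own}, $z$ therefore lies on the path of $v$. The cycle closed by
$v\to z$ meets $E$ in a final segment $K'$ with at least $g-a\ge3$ vertices. Add $K'$
to the frame. The class of $\mathcal A$ for the new frame is contained in
$\mathcal F$, and it is not isolated, by the choice of $m$. So it has a member
$\mathcal A'$ with a free end $v'\ne v$ that sends an arc to $K'$.

Applying Claim~\ref{cl:own} to $\mathcal A'$ shows that $z\in E$. Thus $K'$ and the
arc $v\to z$ form a cycle. Detach this cycle and append it to $v'$, opening it at an
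out-neighbour of $v'$. For the original frame, the result is adjacent to
$\mathcal A'$, and the predecessor of $z$ in $\mathcal A'$ has become a free end.
Again $z\in Q$, a contradiction.
\end{poc}

Put
\[
  T=Y\cup Q,\qquad I=F\cap T,\qquad N=E\setminus(F\cup Q),\qquad
  \mu=|T|-d=|Q|+1-\tau ,
\]
and let $\Delta=2\mu-1-|I|$. By Claim~\ref{cl:closed}, every vertex of $F$ misses
exactly $\mu\ge0$ vertices of $T$. If $I\ne\varnothing$, then $\Delta\ge0$ because
$G[I]$ is oriented. If $I=\varnothing$, then $\Delta=2\mu-1$. From
$|E|=|Q|+|F|-|I|+|N|$ we obtain
\begin{equation}\label{eq:identity}
  |E|-w+1=\Delta+2\tau+|N|-m .
\end{equation}
Also $m\le|N|/3$, since $K\subseteq N$. If $\tau\le0$, then $\mu\ge1$ and
$\Delta\ge0$. So \eqref{eq:identity} is at least $2\tau\ge b\tau$, contrary to
\eqref{eq:fail}.

Let $\tau\ge1$ and put $t=b\tau$. Now \eqref{eq:fail} and \eqref{eq:identity} give
$\Delta\le t-1$ and $|N|\le2t$. By Claim~\ref{cl:closed}, every arc spanned by $E$
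meets $Q\cup N$. As there are $50t$ disjoint such arcs, we have
\[
  |Q|\ge\mu\ge47t\qquad\text{and}\qquad2\mu-t\le|I|\le2\mu .
\]
Thus $G[I]$ is close to a regular tournament, and we show that this conflicts with
\eqref{eq:G}.

Let $M$ be the number of missing arcs from $I$ to $T\setminus I$. For $v\in I$, let
$\nu(v)$ be the number of other vertices of $T$ joined to $v$ in neither direction.
The digraph $G[I]$ has $e(I)=|I|(|I|-\mu)+M\le\binom{|I|}2$ arcs. Hence
\begin{equation}\label{eq:missing}
  M\le|I|\Delta/2\le\mu t,\qquad
  \sum_{v\in I}\nu(v)\le|I|(\mu-1)-e(I)\le|I|\Delta\le2\mu t .
\end{equation}

In a fixed member of $\mathcal F$, every $z\in Q\setminus F$ has a successor
$z^+\notin Q$. For at most $2t$ such $z$ we have $z^+\in N$. For the others,
$z^+\in F$, and $z^+$ misses every in-neighbour of $z$ by \eqref{eq:G}. Such a $z$
has at most $\mu$ in-neighbours in $I$, so it contributes at least $\mu/2$ to $M$. By
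\eqref{eq:missing} there are at most $2t$ of them. Thus $J=Q\cap F\subseteq I$ has
at least $\mu-4t$ vertices.

Let $z\in J$, and let $A$ be its out-neighbourhood in $J$. If $A\ne\varnothing$,
some $z'\in A$ misses more than half of $A$. Since $z$ and $z'$ have the same
out-degree, $z$ misses more than $|A|/2$ out-neighbours of $z'$. By \eqref{eq:G},
none of these equals $z$ or sends an arc to $z$. Hence $|A|\le2\nu(z)$. Counting the
pairs in $J$, we obtain
\[
  18\mu t\le\binom{|J|}2\le\frac52\sum_{z\in J}\nu(z)\le5\mu t .
\]
This contradiction proves \eqref{eq:count}.

\subsection{Joining the paths}

Let $\mathcal Q$ consist of the final branches $B_x$ with $x\in Y\setminus W$,
together with the whole $W$-system if the process stalls, or with the treated paths
if it does not. These paths are disjoint and have at least $bd+a$ vertices in
total. In the first case this is \eqref{eq:count}. In the second they have at least
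$b(1-9\beta)d+\sigma d$ vertices.

The starts of the paths in $\mathcal Q$ lie in $Y$ and include all but at most
$8\beta d$ of its vertices. With at most one exception, the end of a path in
$\mathcal Q$ is the end of a branch or has all its out-neighbours in $Y\cup U$. By
\eqref{eq:Y} and Claim~\ref{cl:process}, such an end sends arcs to the starts of at
least $(1-4\sigma)d$ other paths. Let $B^*$ be the exceptional path, or any member of
$\mathcal Q$ if there is no exception. All but $O(b\sigma d)$ of the original
branches $B_x$ belong to $\mathcal Q$. By the definition of $Y$, every start
therefore receives arcs from the ends of at least $\gamma d/2$ other paths in
$\mathcal Q\setminus\{B^*\}$.

By Claims~\ref{cl:branches} and~\ref{cl:process}, some vertex of $X_0$ has a branch
whose unpriced vertices are unused. These vertices form a path $B^0$ of order $b-1$,
disjoint from all paths in $\mathcal Q$. Its end also sends arcs to at least
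$(1-4\sigma)d$ starts other than that of $B^*$.

Define a digraph $H$ on $\mathcal Q$ as follows. For distinct $B,B'\in\mathcal Q$,
put $B\to B'$ if the end of $B$ sends an arc to the start of $B'$, except that for
$B=B^*$ we use the end of $B^0$. The minimum out-degree and minimum in-degree of $H$
sum to at least $(1-4\sigma+\gamma/2)d\ge|Y|\ge|\mathcal Q|$. In particular, $H$ is
strongly connected.

\begin{theorem}[Ghouila-Houri \cite{GH}]\label{thm:gh}
A strongly connected digraph on $n\ge2$ vertices has a Hamilton cycle if the
in-degree and out-degree of every vertex sum to at least $n$.
\end{theorem}

Take a Hamilton cycle of $H$. Start with $B^0$, continue with the successor of $B^*$
on this cycle, and follow the cycle until $B^*$ has been traversed. This gives a path
of $D$ with at least $(b-1)+(bd+a)$ vertices, so $\ell(D)\ge bd+g-2$.\qed

\section*{AI declaration}

This manuscript, including its proofs, was written by an AI system.

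\end{document}
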